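\documentclass[leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hyp}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{{\mathbb R}}
\def\G{{\mathbb G}}
\def\cH{{\mathcal H}}
\def\cU{{\mathcal U}}
\def\cT{{\mathcal T}}
\def\cS{{\mathcal S}}
\def\cX{{\mathcal X}}
\def\cZ{{\mathcal Z}}
\def\cD{{\mathcal D}}
\def\cK{{\mathcal K}}
\def\hh{{\mathfrak h}}
\def\d{{\partial}}
\def\eps{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title[Energy-critical waves in a waveguide]{Scattering for the
energy-critical wave equation in a three-dimensional waveguide}
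\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing quintic wave equation in an infinite tube of
$\R^3$ with an arbitrary smooth bounded cross section, under Dirichlet
conditions. We show that all finite energy solutions obey a global
Strichartz bound, and scatter. The same holds for the Klein--Gordon
equation on the product of a line and a compact surface. The problem
is both energy-critical and mass-critical. The main step is a rigidity
result for a resonant Schr\"odinger system with infinitely many
different masses.
\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the long time dynamics of the defocusing equation
\begin{equation}\label{eq:nlw}
 \d_t^2u-\d_x^2u-\Delta_yu+\mu u+u^5=0,\qquad u_{\mid y\in\d M}=0,
\end{equation}
where $u:(t,x,y)\in\R\times\R\times M\to\R$. On the cross section $M$
and the constant $\mu$, we make the following hypothesis.
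\begin{hyp}\label{hyp}
$M$ is a smooth, compact, connected Riemannian surface, with or without
boundary, and $\mu\ge0$. If $\d M=\emptyset$, then $\mu>0$.
\end{hyp}
The model case is the wave equation in a tube: $\mu=0$, and $M$ is a
smooth bounded domain of $\R^2$. The Dirichlet operator
$B=-\Delta_y+\mu$ has a real orthonormal eigenbasis,
\[
 Be_j=m_j^2e_j,\qquad 0<m_1\le m_2\le\dots,
\]
so the linear part of \eqref{eq:nlw} is a family of one-dimensional
Klein--Gordon equations with masses $m_j$. The quintic power is
therefore critical twice: it is energy-critical for the total dimension
three, and mass-critical for the single direction in which waves
disperse.
\smallbreak

On $\R^3$, finite energy solutions of the defocusing quintic wave
equation are global and scatter \cite{ShSt,BaSh,BaGe}. Global existence
in bounded domains is due to Burq, Lebeau and Planchon \cite{BLP}.
Scattering has been obtained outside star-shaped obstacles \cite{BSS},
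and recently outside some weakly trapping ones \cite{LaLa}. In a tube,
every ray orthogonal to the axis is trapped. For waveguides, small
smooth solutions are studied in \cite{LeRa,MSS}. Hari and Visciglia
\cite{HaVi} proved scattering at small energy for the Klein--Gordon
equation on $\R^d\times M$, with $M$ closed of dimension at most two,
critical powers included. For large data, Forcella and Hari \cite{FoHa}
treated $\R^d\times\mathbb T$ with powers lying strictly between the
mass-critical and the energy-critical ones, and asked about the
critical cases. Our purpose is to remove the smallness condition for
\eqref{eq:nlw}, where the two critical powers coincide.
\smallbreak

We stress that no geometric condition is imposed on $M$, and no
arithmetic condition on the $m_j$: resonances between transverse modes
are arbitrary.
\smallbreak

Set $\omega=(-\d_x^2+B)^{1/2}$, $\vec u=(u,\d_tu)$, and
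\[
 \cH=(H^1_0\times L^2)(\R\times M),\quad
 \|(u_0,u_1)\|_\cH^2=\|\omega u_0\|_{L^2}^2+\|u_1\|_{L^2}^2,\quad
 S(I)=L^5(I;L^{10}_{xy}).
\]
The linear flow is a unitary group $\cU(t)$ on $\cH$, and $U(t)f$
stands for the first component of $\cU(t)f$. The energy is
$E(\vec u)=\frac12\|\vec u\|_\cH^2+\frac16\|u\|_{L^6}^6$.

\begin{theorem}[Global space-time bound]\label{theo:bound}
Under Assumption~\ref{hyp}, for every $f\in\cH$, \eqref{eq:nlw} has a
unique solution such that $\vec u\in C(\R;\cH)$,
$u\in L^5_{\rm loc}(\R;L^{10}_{xy})$ and $\vec u(0)=f$. Its energy is
constant, and
\[
 \|u\|_{S(\R)}\le\Lambda(E(f)),
\]
for some nondecreasing $\Lambda:[0,\infty)\to[0,\infty)$ depending only
on $M$ and $\mu$.
\end{theorem}

\begin{theorem}[Wave operators and asymptotic completeness]\label{theo:scatt}
Under Assumption~\ref{hyp}, for each solution $u$ as above there are
unique $f_\pm\in\cH$ with
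\[
 \|\vec u(t)-\cU(t)f_\pm\|_\cH\to0\quad\text{as }t\to\pm\infty.
\]
The maps $\vec u(0)\mapsto f_\pm$ are bijections of $\cH$.
\end{theorem}

As for mass-critical Klein--Gordon equations on $\R^d$
\cite{Nak,KSV,IIO}, wide solutions of \eqref{eq:nlw} are governed by a
Schr\"odinger dynamics. Here it is the infinite system \eqref{eq:sys}
below, whose $j$-th component has dispersion $\frac1{2m_j}\d_x^2$.
Resonant systems play a similar part for the Schr\"odinger equation on
waveguides \cite{HaPa}. Dodson's theorems \cite{Do1,Do2} have been
extended to several systems \cite{YaZh,CGZ,Wang}, in which all
components have the same dispersion. Unbounded masses create two
difficulties: slow heavy components can emit fast light ones, and the
usual one-dimensional interaction Morawetz identity has no sign. They
are dealt with in Section~\ref{sec:rigid}.

\begin{remark}
The last condition in Assumption~\ref{hyp} is needed for
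Theorem~\ref{theo:bound} to have a linear counterpart. If
$\d M=\emptyset$ and $\mu=0$, the free waves $\varphi(x-t)$ do not
belong to $S(\R)$.
\end{remark}

\section{Technical preliminaries}

After a dilation, we assume $m_1\ge1$. The letters $K,L,N$ used as
indices run over $\{1,2,4,\dots\}$. A pair $(q,r)$ is admissible if
$\frac2q+\frac1r=\frac12$ and $4\le q\le\infty$.

\subsection{Spectral clusters}

If $h$ is a combination of the $e_j$ with $K\le m_j\le K+1$, for a real
$K\ge1$, then $\|h\|_{L^q(M)}\lesssim K^{1/2-2/q}\|h\|_{L^2}$ for
$8\le q\le\infty$. This is due to Sogge \cite{So} if $\d M=\emptyset$,
and to Smith and Sogge \cite{SmSo} otherwise. Cauchy--Schwarz inequality
and interpolation with $L^2$ give
\begin{align}
 \|h\|_{L^q}&\lesssim K^{1-2/q}\|h\|_{L^2}
 &&\text{for spectrum in }m_j\le K,\ \ 2\le q\le\infty,\label{eq:bern}\\
 \|h\|_{L^6}&\lesssim(\ell/K)^{4/9}K^{2/3}\|h\|_{L^2}
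 &&\text{for spectrum in }K\le m_j\le K+\ell,\ \ 1\le\ell\le K.
 \label{eq:window}
\end{align}

\subsection{Strichartz estimates}

We identify $f=(u_0,u_1)\in\cH$ with $\omega u_0+iu_1\in L^2$. Then
$\cU(t)=e^{-it\omega}$, and $U(t)f=\RE w$ with
$w=\omega^{-1}e^{-it\omega}f$. On the $j$-th mode, $\omega$ has symbol
$\omega_j(\xi)=(m_j^2+\xi^2)^{1/2}$. Given a smooth dyadic partition of
unity generated by $\varphi$, supported in $[\frac12,2]$, let
$f_N=\varphi(\omega/N)f$, $w_N=\varphi(\omega/N)w$ and
$w_{N,K}=\varphi(\sqrt B/K)w_N$.

\begin{lemma}\label{lem:stri}
For $(q,r)$ admissible,
\begin{gather}
 \|w_{N,K}\|_{L^q_tL^r_{xy}}\lesssim(K/N)^{2/q}N^{5/q-1}\|f_N\|_\cH,
 \label{eq:striNK}\\
 \|w\|_{S(\R)}^5\lesssim\|f\|_\cH^2\sup_N\|w_N\|_{S(\R)}^3
 \lesssim\|f\|_\cH^5.\label{eq:stri}
\end{gather}
\end{lemma}
\begin{proof}
We argue mode by mode, as in \cite{TzVi12,HaVi}. On the spectrum of
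$w_{N,K}$ we have $K\lesssim N$ and $\omega_j''\gtrsim K^2/N^3$. Van der
Corput's lemma gives the decay $(K^2|t|/N^3)^{-1/2}$, hence an
$L^2_x\to L^q_tL^r_x$ bound with constant $(N^3/K^2)^{1/q}$. Minkowski
inequality turns it into an $L^q_tL^r_xL^2_y$ bound, and
\eqref{eq:bern} yields \eqref{eq:striNK}, which can be summed in $K$ if
$q<\infty$. Next, expand $w^5$ into products $w_{N_1}\cdots w_{N_5}$
with $N_1\le\dots\le N_5$. Put $w_{N_1}$ in $L^4L^\infty$ and $w_{N_5}$
in $L^{20/3}L^5$. The product is then bounded in $L^1L^2$ by
$C(N_1/N_5)^{1/4}\|f_{N_1}\|\|f_{N_5}\|\sup_N\|w_N\|_S^3$, and Schur's
test gives \eqref{eq:stri}.
\end{proof}

\subsection{The resonant system}

For $a,b\in\ell^2$, write $\<a,b\>=\sum a_j\bar b_j$ and
$|a|^2=\<a,a\>$. Let $m$ be the multiplication by $m_j$. A capital index
denotes a block: $a_K$ is the restriction of $a$ to $K\le m_j<2K$. Let
$\G$ be the closure, in the infinite torus, of the group formed by the
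sequences $g(\theta)=(e^{-im_j\theta})_j$, $\theta\in\R$. Integrating a
continuous function against the Haar probability of $\G$ amounts to
taking its mean value in $\theta$. On $Y=\G\times M$, define
\[
 \Theta a(g,y)=\RE\sum_jm_j^{-1}g_ja_je_j(y),\qquad
 F_j(a)=\int_Y(\Theta a)^5\,\bar g_je_j.
\]
The resonant system, posed in $\hh=L^2(\R;\ell^2)$, is
\begin{equation}\label{eq:sys}
 i\d_ta+\frac1{2m}\d_x^2a=F(a).
\end{equation}
Sobolev embedding gives
$\sup_g\|\Theta a(g,\cdot)\|_{L^{10}(M)}\lesssim|m^{-1/5}a|$. So, by
Bessel inequality,
\begin{equation}\label{eq:lip}
 \|F(a)-F(b)\|_{L^1(I;\hh)}\lesssim
 \big(\|a\|_{\cS(I)}+\|b\|_{\cS(I)}\big)^4\|a-b\|_{\cS(I)},
\end{equation}
where $\|a\|_{\cS(I)}=\|m^{-1/5}a\|_{L^5(I;L^{10}_x\ell^2)}$. If
$i\d_t\psi+\frac1{2m}\d_x^2\psi=f$, the scalar Strichartz estimates
and Minkowski inequality give, for admissible pairs,
\begin{equation}\label{eq:striS}
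 \|m^{-1/q}\psi\|_{L^qL^r}\lesssim\|\psi(t_0)\|_\hh
 +\|m^{1/\tilde q}f\|_{L^{\tilde q'}L^{\tilde r'}}.
\end{equation}
The definitions and the invariance of the Haar measure yield
\begin{equation}\label{eq:alg}
 \RE\<F(a),m^{-1}b\>=\int_Y(\Theta a)^5\Theta b,\quad
 F(ga)=gF(a)\ \ (g\in\G),\quad \IM\<F(a),a\>=0.
\end{equation}
For the last identity, differentiate $\int_Y(\Theta(g(\theta)a))^6$ in
$\theta$. Thus $\|a(t)\|_\hh$ is conserved. The system is invariant
under $a\mapsto\bar a(-t)$, and under the following \emph{symmetries}:
translations, the action of $\G$, the scalings
$N^{1/2}a(N^2t,Nx)$, $N>0$, and the Galilean transforms
$e^{im(vx-v^2t/2)}a(t,x-vt)$.

The next lemma says that heavy components are weakly coupled. We view
$F$ as a real five-linear map.

\begin{lemma}\label{lem:multi}
Let $\delta=1/9$. If $b^i$ belongs to the block $K_i$, and
$K_*=\max_{1\le i\le6}K_i$, then
\[
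 |F(b^2,\dots,b^6)_{K_1}|\lesssim
 K_1K_*^{-4/3-\delta}(K_3K_4K_5K_6)^{-1/6}\prod_{i=2}^6|b^i|.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:bern}, $\|\Theta a_K\|_{L^q(Y)}\lesssim K^{-2/q}|a_K|$. We
claim the improvement $\|\Theta a_K\|_{L^8(Y)}\lesssim K^{-3/8}|a_K|$.
Let $\zeta$ be a Schwartz function with $|\zeta|\ge1$ on $[0,1]$ and
$\hat\zeta$ supported in $[-1,1]$, and
$h=\zeta(\theta)\sum c_je^{-im_j\theta}e_j(y)$, with $c$ in the block
$K$. Hausdorff--Young inequality in $\theta$, Minkowski inequality and
the cluster bound give
\[
 \|h\|_{L^8_{\theta y}}\lesssim\|\hat h\|_{L^{8/7}_\tau L^8_y}
 \lesssim K^{3/8}K^{1/4}|c|.
\]
Taking $c=m^{-1}ga_K$ and averaging over $g$ proves the claim.

By duality, we have to estimate $K_1\int_Y\prod_{i=1}^6\Theta b^i$, for
$|b^i|=1$. Only modes with $\sum\pm m_{j_i}=0$ contribute, so the two
largest blocks are comparable to $K_*$. Let $K'$ be the third largest.
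H\"older inequality with exponents $(2,2,\infty,\dots)$ bounds the
integral by $CK_*^{-2}$, and with exponents
$(\frac{16}7,\frac{16}7,8,\infty,\dots)$ by $CK_*^{-7/4}K'^{-3/8}$. A
geometric mean of the two bounds is $CK_*^{-2-\delta}(K_*/K')^{1/3}$. It
remains to note that at least two of $K_3,\dots,K_6$ are at most $K'$.
\end{proof}

\section{Cauchy problem and wave operators}\label{sec:cauchy}

Let $I$ be an interval, and $t_0$ a point or an endpoint of $I$,
possibly infinite. Set
$\cD h(t)=-\int_{t_0}^t\omega^{-1}\sin((t-s)\omega)h(s)ds$. By
\eqref{eq:stri} and Minkowski inequality,
$\|\cD h\|_{S(I)}\lesssim\|h\|_{L^1(I;L^2)}$.

\begin{lemma}\label{lem:stab}
For all $A>0$ there is $\eps(A)>0$ with the following property. If
\[
 \tilde u=U(t)f+\cD\tilde u^5+e,\qquad\|\tilde u\|_{S(I)}\le A,\qquad
 \|e\|_{S(I)}\le\eps(A),
\]
then $u=U(t)f+\cD u^5$ has a unique solution in $S(I)$, and
$\|u-\tilde u\|_{S(I)}\le C(A)\|e\|_{S(I)}$.
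\end{lemma}
\begin{proof}
Cut $I$ into $O(1+A^5)$ intervals on which $\|\tilde u\|_S$ is smaller
than an absolute constant. Starting from $t_0$, solve the equation for
$u-\tilde u$ by contraction on each of them. The intervals already
treated contribute a source controlled by the norms of $u-\tilde u$ on
them, so these norms grow at most geometrically. Uniqueness is proved
the same way.
\end{proof}

The case $\tilde u=0$ gives a solution as soon as
$\|U(t)f\|_{S(I)}$ is small. The usual consequences follow. Solutions
exist locally, depend continuously on the data, and the existence time
is uniform on compact subsets of $\cH$. Small data give global
solutions with $\|u\|_{S(\R)}\lesssim\|f\|_\cH$. A solution can be
continued as long as its $S$ norm stays finite. Since
$u^5\in L^1_{\rm loc}L^2$, the energy is conserved. In view of
\eqref{eq:lip} and \eqref{eq:striS}, Lemma~\ref{lem:stab} and the above
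existence statements also hold for \eqref{eq:sys}, with $\hh$ and
$\cS$ in place of $\cH$ and $S$.

Theorem~\ref{theo:scatt} now follows from Theorem~\ref{theo:bound}.
Indeed, if $u\in S(\R)$, the derivative of $\cU(-t)\vec u(t)$ is
integrable, which defines $f_\pm$. Conversely, Lemma~\ref{lem:stab} with
$t_0=\pm\infty$ provides a unique solution near $\pm\infty$ with a given
asymptotic state, and Theorem~\ref{theo:bound} extends it to $\R$. The
rest of the paper proves Theorem~\ref{theo:bound}.

\section{Rigidity for the resonant system}\label{sec:rigid}

Let $\cK$ be a set of nonzero solutions of \eqref{eq:sys} on $[0,1]$,
compact in $C([0,1];\hh)\cap\cS([0,1])$. We may assume it invariant
under $\G$ and under $a\mapsto\bar a(1-t)$. A \emph{chain} is a solution
$a$, defined on a union of consecutive intervals
$J_k=[t_k,t_k+N_k^{-2}]$, $k\ge0$, $t_0=0$, whose restriction to each
$J_k$ is obtained from an element of $\cK$ by the scaling of parameter
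$N_k>0$, a Galilean transform of velocity $v_k$, and a translation.

\begin{proposition}\label{prop:chain}
There is no chain.
\end{proposition}

The overall scheme is Dodson's \cite{Do1}: a long time estimate, then a
discussion according to the convergence of $\sum N_k$. Suppose that $a$
is a chain; constants may depend on $a$ and $\cK$.

A sequence of symmetries whose parameters leave every compact set tends
weakly to zero on $\hh$. The symmetry relating the two descriptions of
$a(t_{k+1})$ has therefore bounded parameters. In particular,
\begin{equation}\label{eq:steps}
 N_{k+1}\approx N_k,\qquad|v_{k+1}-v_k|\lesssim N_k.
\end{equation}
We may assume $N_k\le1$. If $(N_k)$ is bounded, rescale. If not, take
$k_n\to\infty$ with $N_{k_n}=\max_{k\le k_n}N_k$, normalize the step
$J_{k_n}$, and reverse time. The parameters of each given step of these
finite chains are bounded, and a diagonal extraction produces a chain
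with $N_k\le1$.

Let $N(t)=N_k$ on $J_k$, let $v(t)$ interpolate linearly the values
$v(t_k)=v_k$, and set
\[
 \kappa(J)=\int_JN(t)^3dt.
\]
Then $\kappa(J_k)=N_k$, and $v$ varies by at most $C_0\kappa(J)$ on $J$.

\subsection{Velocity cutoffs}

Fix an even $\chi\in C_c^\infty((-2,2);[0,1])$, equal to one on
$[-1,1]$. With $D=-i\d_x$, let
\[
 P_{\nu,v}=\chi\Big(\frac{D/m-v}\nu\Big),\quad Q_{\nu,v}=1-P_{\nu,v},
 \quad P_\nu=P_{\nu,0},\quad Q_\nu=Q_{\nu,0}.
\]
On the block $K$, the kernel of $P_{\nu,v}$ is bounded by
$CK\nu\<K\nu x\>^{-4}$, and the same is true with any other function of
$C_c^\infty$ in place of $\chi$. By compactness,
\begin{equation}\label{eq:tail}
 \|Q_{\nu,v}a\|_{L^\infty(J_k;\hh)}+\|Q_{\nu,v}F(a)\|_{L^1(J_k;\hh)}\to0
 \quad\text{as }\nu/N_k\to\infty,
\end{equation}
uniformly in $k$ and in $|v-v_k|\le\nu/2$.

Space-time norms are now taken on $J\times\R$, with $J$ a compact
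interval. For $\psi$ with values in the block $K$, define
\[
 \|\psi\|_\cX=\sup_{L}\sup_{h\in\R}\ \max(K,L)^{-1/6}L^{-1/3}
 \big\|\,|\psi(t,x)|\,|a_L(t,x+h)|^2\big\|_{L^2}.
\]
This seminorm is translation invariant, so the above multipliers are
bounded for it. Set
\[
 Z(\nu,J)=\sup_K\Big(\|Q_{\nu,v}a_K\|_\cX^2
 +K^{-1}\|Q_{\nu,v}a_K\|_{L^6}^6\Big),\qquad v=v(\min J).
\]
It is Galilean invariant, and by H\"older inequality,
\begin{equation}\label{eq:Ztriv}
 Z(\nu,J)\lesssim\|m^{-1/6}a\|_{L^6(J\times\R)}^6.
\end{equation}
Two small constants will be chosen later: first $\eta$, then
$\sigma\le\eta/(20C_0)$. Until they are chosen, implicit constants do
not depend on them. Call $J$ a \emph{$\nu$-interval} if
$\kappa(J)\le\sigma\nu$, and let $Z(\nu)$ be the supremum of $Z(\nu,J)$
over $\nu$-intervals. Finally, set
\[
 \cZ(\nu,J)=\sum_{l\ge0}2^{-(2+\delta/2)l}
 \Big(1+\frac{\kappa(J)}{\sigma\nu_l}\Big)Z(\nu_l),\qquad
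 \nu_l=\frac{2^{-l}\nu}{100}.
\]

\begin{lemma}\label{lem:source}
Assume $|v(t)|\le\nu/10$ on $J$. For $\psi$ with values in the block $K$,
\begin{gather}
 \|Q_\nu a_K\|_\cX^2+K^{-1}\|Q_\nu a_K\|_{L^6}^6\lesssim\cZ(\nu,J),
 \label{eq:fast}\\
 \iint|\psi|\Big(|Q_\nu F(a)_K|+|F(a)_K-F(P_\nu a)_K|\Big)
 \lesssim K^{-\delta/2}\|\psi\|_\cX\,\cZ(\nu,J)^{1/2}.\label{eq:source}
\end{gather}
\end{lemma}
\begin{proof}
Cut $J$ into at most $n_l=1+\kappa(J)/(\sigma\nu_l)$ intervals $J'$
which are $\nu_l$-intervals. On $J'$, set $w^l=Q_{\nu_l,v'}a$, where
$v'=v(\min J')$. Then
$\|w^l_L\|_\cX^2+L^{-1}\|w^l_L\|_{L^6}^6\le n_lZ(\nu_l)$ for all $L$.
Since $Q_\nu a=Q_\nu w^0$, \eqref{eq:fast} follows.

Consider $Q_\nu F(a_{K_2},\dots,a_{K_6})_K$, and write $K_*=2^lK$. The
component $F_j$ consists of monomials for which
$m_j=\sum\pm m_{j_i}$, and whose frequencies add with the same signs.
Hence $\xi-m_jv'=\sum\pm(\xi_i-m_{j_i}v')$. If $a$ is replaced by
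$a-w^l$ in the five arguments, this number is at most
$20K_*\nu_l=K\nu/5$ in absolute value, and $Q_\nu$ annihilates the
result. We are left with five terms, in which one argument, say the
first, is $w^l_{K_2}$. The other arguments are dominated by averages of
translates of $|a_{K_i}|$. For arbitrary translates of the factors,
Cauchy--Schwarz inequality gives
\[
 \iint|\psi||w^l_{K_2}|\prod_{i=3}^6|a_{K_i}|\le
 K_*^{1/3}(K_3K_4K_5K_6)^{1/6}\|\psi\|_\cX\|w^l_{K_2}\|_\cX.
\]
By Lemma~\ref{lem:multi}, the contribution to \eqref{eq:source} is at
most $C2^{-l}K_*^{-\delta}\|\psi\|_\cX(n_lZ(\nu_l))^{1/2}$. For a given
$K_*$, there are $O((1+\log K_*)^5)$ choices of blocks, and we sum in
$l$ by Cauchy--Schwarz inequality. The difference $F(a)-F(P_\nu a)$ is
treated in the same way, with $Q_\nu a$ in place of $w^l$.
\end{proof}

The mass density of $P_\nu a$ has the source
$2\IM\<P_\nu F(a),P_\nu a\>$. To handle it, let $\Psi(x)$ be real,
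bounded and Lipschitz. Using $\IM\<F(a),a\>=0$ and
$P_{\nu/2}(1-P_\nu^2)=0$, we find
\begin{equation}\label{eq:comm}
\begin{aligned}
 \int\Psi\IM\<P_\nu F(a),P_\nu a\>&=\IM\int\<F(a),R\>
 -\IM\int\<Q_{\nu/2}F(a),\Psi(1+P_\nu)Q_\nu a\>,\\
 R&=[P_\nu,\Psi]P_\nu a-[P_{\nu/2},\Psi](1-P_\nu^2)a.
\end{aligned}
\end{equation}
If $|v(t)|\le\nu/20$ on $J$, and $\Psi$ is allowed to depend on $t$,
Lemma~\ref{lem:source} bounds the time integral of the term containing
$Q_{\nu/2}F(a)$ by
\begin{equation}\label{eq:comm2}
 C\|\Psi\|_{L^\infty}\cZ(\nu,J)^{1/2}\cZ(\nu/2,J)^{1/2}.
\end{equation}

\subsection{Long time estimates}

The next lemma expresses that a fast wave crosses the slow mass only
once. It is a bilinear virial estimate in the spirit of \cite{PlVe}.
Such estimates were applied to forced waves on long intervals in
\cite{Do2} and \cite{Wang}.

\begin{lemma}\label{lem:smooth}
Let $\eta$ be small, and assume $\sup_{\nu'}Z(\nu')\le\eta^3$. Let $J$
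be a $\nu$-interval with $v(\min J)=0$. Let $\psi\in C(J;\hh)$ take
values in the block $K$, with $\hat\psi_j$ supported in
$|\xi|\ge m_j\nu/2$, and
$i\d_t\psi+\frac1{2m}\d_x^2\psi=f\in L^1(J;\hh)$. Then
\[
 \|\psi\|_\cX^2\lesssim\eta\big(A+K^{-1/3}\|\psi\|_{L^6}^2\big),\qquad
 A=\|\psi\|_{L^\infty\hh}^2+\sup_h\iint|\psi(t,x+h)||f(t,x)|.
\]
\end{lemma}
\begin{proof}
Let $\nu'=\eta\nu$, $p=P_{\nu'}a$ and $q=a-p$. On $J$ we have
$|v|\le\nu'/20$, and $\cZ(\nu',J)+\cZ(\nu'/2,J)\lesssim\eta^2$. By
\eqref{eq:fast} and Bernstein inequality,
\begin{equation}\label{eq:pq}
 L^{-1}\|q_L\|_{L^6}^6\lesssim\eta^2,\qquad
 \|p_L\|_{L^\infty}^2\lesssim L\nu'.
\end{equation}
Let $k_L$ be the probability density proportional to $\<L\nu'x\>^{-4}$,
and
\[
 \rho=\sum_Lk_L*|p_L|^2,\qquad
 \jmath=\sum_Lk_L*\RE\<m^{-1}Dp_L,p_L\>.
\]
The kernel bounds give
$|p_L|^2+\nu'^{-2}|m^{-1}Dp_L|^2\lesssim k_L*|p_L|^2$. Since
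$k_L*k_L\lesssim k_L$, we get $|p_L|^2\lesssim\rho$ and
$|\jmath|\lesssim\nu'\rho$. Moreover,
\[
 \d_t\rho+\d_x\jmath=s:=2\sum_Lk_L*\IM\<P_{\nu'}F(a)_L,p_L\>.
\]
Set $\beta(\psi)=\sup_h\iint|\psi(t,x+h)|^2\rho(t,x)$. By \eqref{eq:pq},
\[
 \|\psi\|_\cX^2\lesssim\nu'\beta(\psi)
 +\eta^{4/3}K^{-1/3}\|\psi\|_{L^6}^2,
\]
so it suffices to prove $\beta(\psi)\lesssim A/\nu$.

Let $c>0$ be a small absolute constant. By a smooth partition of unity
in $D/m$, write $\psi$ as a sum of pieces $\phi$, each with spectrum in
$|\xi/m_j-V|\le c|V|$, where $V=\pm(1+c)^i\nu/2$, $i\ge0$. Since
$\beta^{1/2}$ is a seminorm, it is enough to show that
$\beta(\phi)\lesssim A/|V|$. Note that $\phi$ is bounded, so
$\beta=\beta(\phi)$ is finite.

Let $r=|\phi(t,x+h)|^2$ and $\Psi=\int_{-\infty}^xr$, so that
$0\le\Psi\lesssim A$. The mass current of $\phi$ is
$V|\phi|^2+\RE\<(D/m-V)\phi,\phi\>$, and $D/m-V$ acts on $\phi$ through
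a kernel of mass $O(c|V|)$. Integrating
$\frac d{dt}\int\Psi\rho$ over $J$, we obtain
\begin{equation}\label{eq:divcurl}
 |V|\iint r\rho\le C(c|V|+\nu')\beta+C_cA+\Big|\iint\Psi s\Big|.
\end{equation}
We apply \eqref{eq:comm}, with $\nu'$, to the last term. The
convolutions with $k_L$ only add
$P_{\nu'}\big((k_L*\Psi-\Psi)p_L\big)$ to $R_L$. The quantity
\eqref{eq:comm2} is $O(A)$. To estimate $R$, introduce
\[
 \Delta_L(t,x)=\int\<L\nu'h'\>^{-2}r(t,x+h')dh'\lesssim A.
\]
Both $|\Psi(t,x+h')-\Psi(t,x)|$ and $\Delta_L(t,x+h')$ are at most
$C\<L\nu'h'\>^2\Delta_L(t,x)$. Hence $|R_L|$ is bounded by $C\Delta_L$
times an average of translates of $|a_L|$. Lemma~\ref{lem:multi} and the
arithmetic-geometric inequality yield
\[
 \iint|\<F(a),R\>|\lesssim\sum_{K_1,\dots,K_6}\frac{K_1}{K_*^{1+\delta}}
 \sup_{L\le K_*}\sup_{h'}\frac1L\iint\Delta_{K_1}(t,x)|a_L(t,x+h')|^6.
\]
By \eqref{eq:pq}, $q_L$ contributes $O(A)$ to the supremum, and $p_L$
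contributes at most
\[
 CL^{-1}(L\nu')^2(K_1\nu')^{-1}\beta\le C(K_*/K_1)\nu'\beta.
\]
Therefore $|\iint\Psi s|\lesssim A+\nu'\beta$. Take the supremum over
$h$ in \eqref{eq:divcurl}. Since $\nu'\le2\eta|V|$, the terms containing
$\beta$ are absorbed if $c$ and $\eta$ are small.
\end{proof}

\begin{proposition}\label{prop:long}
For every small $\eta$, there is $\sigma$ such that
$\sup_\nu Z(\nu)\le\eta^3$, and $Z(\nu)\to0$ as $\nu\to\infty$. For a
$\nu$-interval $J$, let $v=v(\min J)$ and
$d=\min_{t\in J}\|Q_{\nu,v}a(t)\|_\hh^2$. Then, with constants
independent of $\eta$,
\begin{equation}\label{eq:rec}
 Z(\nu,J)\lesssim d+\eta\cZ(\nu,J),\qquad
 \|Q_{\nu,v}a\|_{L^\infty(J;\hh)}^2\lesssim d+\cZ(\nu,J).
\end{equation}
\end{proposition}
\begin{proof}
We first prove \eqref{eq:rec} assuming $Z^*:=\sup_\nu Z(\nu)\le\eta^3$.
We may suppose $v=0$. Write $\cZ=\cZ(\nu,J)\lesssim Z^*$, and let $t_*$
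realize $d$. The second inequality follows from the $L^2$ identity for
$Q_\nu a$, \eqref{eq:fast} and \eqref{eq:source}, summed over $K$.

Let $\psi=Q_\nu a_K$ and $f=Q_\nu F(a)_K=Q_{\nu/2}f$. Pair the Duhamel
integral of $f$, issued from $t_*$, with a smooth $\gamma$ supported on
one side of $t_*$. The result is bounded by $\iint|f||\phi|$, where
$\phi$ solves the linear equation with source $Q_{\nu/2}\gamma$ and
vanishes at the corresponding endpoint of $J$. By \eqref{eq:striS} and
Lemma~\ref{lem:smooth}, $\|\phi\|_\cX\lesssim K^{1/6}\|\gamma\|_{L^{6/5}}$.
Together with \eqref{eq:source}, this shows
\[
 K^{-1/3}\|\psi\|_{L^6}^2\lesssim d+\cZ.
\]
Now apply Lemma~\ref{lem:smooth} to $\psi$ itself, for which
$A\lesssim d+\cZ$. We get
$Z(\nu,J)\lesssim\eta(d+\cZ)+(d+\cZ)^3$, hence \eqref{eq:rec}.

Let $\eps>0$. By \eqref{eq:tail}, there is $C_\eps$ such that $d\le\eps$
whenever $N(t)\le\nu/C_\eps$ for some $t\in J$. If there is no such $t$,
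then $\int_JN^2\le C_\eps\sigma$, so $Z(\nu,J)\le\eps$ for $\sigma$
small, by \eqref{eq:Ztriv} and the compactness of $\cK$. Thus
$Z^*\le\eta^3$ implies $Z^*\le C\eps+C\eta^4\le\eta^3/2$, for suitable
$\eta$, $\eps$ and $\sigma$. All the above estimates on $J$ involve only
subintervals of $J$. They remain true if only intervals contained in
$[0,T]$ are allowed in the definition of $Z(\nu)$. The resulting $Z^*$
vanishes for $T=0$, and it is continuous in $T$, by the H\"older bound
behind \eqref{eq:Ztriv}. So $Z^*\le\eta^3$.

Finally, $N\le1$ implies that $d\to0$ uniformly as $\nu\to\infty$. Then
\eqref{eq:rec} gives $\limsup Z(\nu)\le C\eta\limsup Z(\nu)$, and this
limit is zero.
\end{proof}

\subsection{The case $\sum N_k<\infty$}

Let $\nu_*=\sigma^{-1}\sum N_k$. For $\nu\ge\nu_*$, all intervals are
$\nu$-intervals. If the right endpoint of $J$ is moved to $t_k$, with
$k\to\infty$, then $Z(\nu,J)$ increases, and $d\to0$ since $N_k\to0$. So
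\eqref{eq:rec} yields
\[
 Z(\nu)\le C\eta\sum_{l\ge0}2^{-(2+\delta/2)l}(1+\nu_*/\nu_l)Z(\nu_l),
 \qquad\nu\ge\nu_*.
\]
Let $\alpha=2+\delta/4$. If $\eta$ is small enough, an induction on the
ranges $100^i\le\nu/\nu_*<100^{i+1}$ gives $Z(\nu)\le(\nu_*/\nu)^\alpha$.
Indeed, $(1+\nu_*/\nu_l)Z(\nu_l)\le2(\nu_*/\nu_l)^\alpha$, by the
induction hypothesis if $\nu_l\ge\nu_*$, and because $Z\le1$ otherwise.
The second part of \eqref{eq:rec} then shows that
\[
 \sup_t\|Q_{\nu,v(0)}a(t)\|_\hh^2\lesssim(\nu_*/\nu)^{\alpha},
 \qquad\nu\ge\nu_*.
\]
After a Galilean transform, $v_k\to0$. Since $\alpha>2$ and $N_k\to0$,
this bound and \eqref{eq:tail} imply $\|m^{-1}\d_xa(t_k)\|_\hh\to0$.

The Hamiltonian of \eqref{eq:sys} is
$H(b)=\frac14\|m^{-1}\d_xb\|_\hh^2+\frac16\int_\R\int_Y(\Theta b)^6$. By
Lemma~\ref{lem:multi} and Gagliardo--Nirenberg inequality, its second
term is at most
\[
 C\sup_KK^{-2}\|b_K\|_{L^6_x}^6\lesssim\|b\|_\hh^4\|m^{-1}\d_xb\|_\hh^2.
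\]
Let $\Pi_n$ be the projection onto $j\le n$, $|\xi|\le n$. The system
with nonlinearity $\Pi_nF$ and datum $\Pi_na(t_k)$ conserves $H$. By
\eqref{eq:lip} and the proof of Lemma~\ref{lem:stab}, its solution
converges to $a$ in $C([0,t_k];\hh)$. Therefore
\[
 \|m^{-1}\d_xa(0)\|_\hh\lesssim\|m^{-1}\d_xa(t_k)\|_\hh\to0,
\]
which contradicts $a\neq0$.

\subsection{The case $\sum N_k=\infty$: Morawetz estimate}

From now on, $\eta$ and $\sigma$ are fixed. We use an interaction
functional built on densities summed over all transverse modes, as for
Schr\"odinger equations with partial confinement \cite{ACS,TzVi16,CaGa}.
Because the masses differ, the quantum pressure contributes a term with
no sign. We make it negligible by spreading the weight over a large,
slowly varying scale, a device introduced in \cite{Do3} for the focusing
equation.

Given an integer $\ell$, let $\tilde N_k=\max_{I\ni k}\min_{i\in I}N_i$,
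where $I$ runs over the sets of $\ell$ consecutive nonnegative integers.
By \eqref{eq:steps}, $C^{-\ell}N_k\le\tilde N_k\le N_k$. Shifting an
optimal $I$ by one shows two more facts, uniformly in $\ell$:
$\tilde N_{k+1}\approx\tilde N_k$, and $\tilde N_k\approx N_k$ whenever
$\tilde N_{k+1}\ne\tilde N_k$. Each set $\{k:\tilde N_k>\lambda\}$ is a
union of runs of length at least $\ell$. Counting their endpoints and
integrating over $0<\lambda<1$, we get
\[
 \sum_{k<k_0}|\tilde N_{k+1}-\tilde N_k|\lesssim1+\frac\Sigma\ell,
 \qquad\Sigma=\sum_{k<k_0}\tilde N_k.
\]
Let $0<\eps<1$, let $n(t)$ interpolate linearly the values
$n(t_k)=\eps\tilde N_k$, and let $J=[0,t_{k_0}]$. The above properties
give
\begin{equation}\label{eq:n}
 \int_Jn^3dt\lesssim\eps^3\Sigma,\qquad
 \int_J\frac{\dot n^2}{n^3}dt\lesssim\frac1\eps\Big(1+\frac\Sigma\ell\Big).
\end{equation}

Assume $v(0)=0$, and set $\nu=\kappa(J)/\sigma$. The notation $o(\cdot)$
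refers to $k_0\to\infty$, so that $\nu\to\infty$. By
Proposition~\ref{prop:long}, $\cZ(\nu,J)+\cZ(\nu/2,J)=o(1)$. Let
$b=P_\nu a$, $e=P_\nu F(a)-F(b)$, and
\[
 \rho=|b|^2,\quad\jmath=\RE\<m^{-1}Db,b\>,\quad
 \mathsf k=|m^{-1}\d_xb|^2,\quad\mathsf p=\int_Y(\Theta b)^6.
\]
Summing the local conservation laws of the components, and using
\eqref{eq:alg}, we find
\begin{align*}
 \d_t\rho+\d_x\jmath&=s:=2\IM\<e,b\>=2\IM\<P_\nu F(a),P_\nu a\>,\\
 \d_t\jmath+\d_x\Big(\mathsf k+\frac23\mathsf p
 -\frac14\d_x^2|m^{-1}b|^2\Big)
 &=v(t)s+2\RE\<e,z\>-\d_x\RE\<e,m^{-1}b\>,
\end{align*}
where $z=i(D/m-v(t))b$. Compactness and $N\le1$ give
$\|z\|_{L^\infty\hh}=o(\nu)$, hence
$\|\jmath-v\rho\|_{L^\infty L^1}=o(\nu)$. We also have
\begin{equation}\label{eq:z}
 \|z_K\|_\cX\lesssim\nu.
\end{equation}
To see this, decompose $z$ dyadically according to
$|\xi/m_j-v(t)|\approx\nu'\lesssim\nu$. Cut $J$ into $O(\nu/\nu')$
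intervals $J'$ which are $(\nu'/10)$-intervals. On $J'$, the dyadic
piece is the image of $Q_{\nu'/10,v(\min J')}a_K$ by a kernel with a
time-independent majorant of mass $O(\nu')$. So its $\cX$ seminorm on
$J$ is $O(\nu'(\nu/\nu')^{1/2})$, and \eqref{eq:z} follows by summation.

Let $W(t,r)=\arctan(n(t)r)$, and
\[
 \mathcal M(t)=\iint W(t,x-x')\jmath(t,x)\rho(t,x')dxdx'.
\]
As $W$ is odd, $\jmath$ may be replaced by $\jmath-v\rho$, so
$\mathcal M=o(\nu)$. With a prime denoting evaluation at $x'$,
\[
 \dot{\mathcal M}=\iint\Big(W_r(\mathsf k\rho'-\jmath\jmath')
 +W_t\jmath\rho'+\frac23W_r\mathsf p\rho'
 -\frac14W_{rrr}|m^{-1}b|^2\rho'\Big)+\mathcal E,
\]
where, using again that $W$ is odd,
\[
 \mathcal E=2\int(W*\rho)\RE\<e,z\>+\int(W_r*\rho)\RE\<e,m^{-1}b\>
 -\int\Psi s,\qquad\Psi=W*(\jmath-v\rho).
\]
We claim that $\int_J\mathcal E=o(\nu)$. For the first term, this
follows from \eqref{eq:source} and \eqref{eq:z}. For the second one,
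\eqref{eq:tail}, \eqref{eq:striS} and \eqref{eq:lip} give
$\|e\|_{L^1(J_k;\hh)}=o(1)$ uniformly in $k$, while $W_r\lesssim N_k$ on
$J_k$, and $\sum_{k<k_0}N_k=\sigma\nu$. For the third one, use
\eqref{eq:comm}. The quantity \eqref{eq:comm2} is $o(\nu)$. On $J_k$, we
have $\|R\|_\hh\lesssim\nu^{-1}\|\d_x\Psi\|_{L^\infty}=o(N_k)$ and
$\|F(a)\|_{L^1(J_k;\hh)}\lesssim1$. The claim follows.

Let $V=\jmath/\rho$. Since $\mathsf k\ge\rho V^2$, symmetrization shows
that the first two terms of $\dot{\mathcal M}$ are bounded from below by
\[
 \frac12\iint\Big(W_r(V-V')^2+W_t(V-V')\Big)\rho\rho'
 \ge-\frac18\iint\frac{W_t^2}{W_r}\rho\rho'\ge-C\frac{\dot n^2}{n^3}.
\]
The fourth term is $O(n^3)$. For the third one, note that
$W_r\gtrsim\eps\tilde N_k\<N_kr\>^{-2}$ on $J_k$. The functional
$\int_0^1\iint\<x-x'\>^{-2}\mathsf p\rho'$ is continuous and positive on
$\cK$, because $\int_Y(\Theta a)^2=\frac12|m^{-1}a|^2$. By
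\eqref{eq:tail}, for $k_0$ large, the integral of the third term over
$J_k$ is thus at least $c\eps\tilde N_k$. Integrating over $J$ and using
\eqref{eq:n}, we arrive at
\[
 c\eps\Sigma\le C\eps^3\Sigma+\frac C\eps\Big(1+\frac\Sigma\ell\Big)
 +o(\nu),
\]
with $c,C$ independent of $\eps$ and $\ell$. Choose $\eps$ small, then
$\ell$ large. Since $\Sigma\ge C^{-\ell}\sigma\nu$, letting
$k_0\to\infty$ gives a contradiction. Proposition~\ref{prop:chain} is
proved.

\section{Profile decomposition}

We adapt the decompositions of \cite{BaGe} and \cite{KSV}. Throughout,
we pass to subsequences freely.

\subsection{Frames}

A \emph{frame} consists of sequences $t_n,x_n\in\R$ and $\lambda_n>0$,
of one of the three types below. It comes with a limit equation, whose
data space, linear group and Strichartz space are denoted by
$\cH_\infty$, $\cU_\infty$ and $S_\infty$. It also comes with a time
scale $\tau_n$, linear maps $G_n:\cH_\infty\to\cH$, and linear maps
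$\Sigma_n:S_\infty\to S$. We write the formulas for $t_n=x_n=0$, with
$T=t/\tau_n$. In general, $G_n$ is translated by $x_n$, and $\Sigma_n$
by $(t_n,x_n)$.
\smallbreak

\noindent{\bf Type I.} Here $\lambda_n=\tau_n=1$, the limit equation is
\eqref{eq:nlw}, and $G_n,\Sigma_n$ are the identity.
\smallbreak

\noindent{\bf Type E.} Here $\tau_n=\lambda_n\to0$, and we are given
$y_n\to y_*$ in $M$. Either $\dist(y_n,\d M)/\lambda_n\to\infty$, and
$\mathcal O=\R^3$; or $y_n\in\d M$, and $\mathcal O$ is a half-space.
The limit equation is $\d_T^2A-\Delta A+A^5=0$ in $\mathcal O$, with
$\cH_\infty=(\dot H^1_0\times L^2)(\mathcal O)$. Use a chart near $y_*$
which flattens the boundary, and in which the metric is Euclidean at
$y_*$. With $X=(x,y-y_n)/\lambda_n$,
\[
 G_n\phi=\chi_n(X)\big(\lambda_n^{-1/2}\phi_0(X),
 \lambda_n^{-3/2}\phi_1(X)\big),\qquad
 \Sigma_nA=\chi_n(X)\lambda_n^{-1/2}A(T,X),
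\]
where $\chi_n=\chi(|X|/R_n)$ and $R_n\to\infty$ slowly enough. Every
finite energy solution of the limit equation is global and belongs to
$L^5(\R;L^{10})$. For $\R^3$, see \cite{ShSt,BaSh,BaGe}; the half-space
follows by odd reflection.
\smallbreak

\noindent{\bf Type S.} Here $\lambda_n\to\infty$, and we are given
$v_n\to v\in(-1,1)$. Let $\gamma_n=(1-v_n^2)^{-1/2}\to\gamma$,
$\tau_n=\gamma_n\lambda_n^2$, $X=\gamma_n(x-v_nt)/\lambda_n$ and
$\theta=\gamma_n(t-v_nx)$. The limit equation is \eqref{eq:sys}, and
$\cH_\infty=\hh$ with the norm $\gamma^{1/2}\|\cdot\|_\hh$. In complex
notation,
\[
 G_n\phi=\frac{\gamma_n}{\lambda_n^{1/2}}\sum_je^{im_j\gamma_nv_nx}
 \phi_j\Big(\frac{\gamma_nx}{\lambda_n}\Big)e_j,\qquad
 \Sigma_nA=\lambda_n^{-1/2}\,\Theta\big(A(T,X)\big)(g(\theta),y).
\]
Note that $\|\Sigma_nA\|_S\le C\gamma_n^{1/10}\|A\|_\cS$.
\smallbreak

Set $\cT_n=\cU(-t_n)G_n$. In all cases $\cT_n$ and $\Sigma_n$ are
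uniformly bounded, and $\|\cT_n\phi\|_\cH\to\|\phi\|_{\cH_\infty}$. All
Hilbert spaces are regarded as real. A bounded sequence $f_n$ is
\emph{null} in the frame if $\cT_n^*f_n\rightharpoonup0$. A \emph{test
function} is a smooth function, compactly supported in the interior of
the limit space-time, with finitely many components for type S.

For types I and E, let $U_\infty\phi$ be the first component of
$\cU_\infty\phi$, and set $\mathcal F(A)=(0,-A^5)$ and $\iota c=(0,c)$.
For type S, set $U_\infty=\cU_\infty$, $\vec A=A$,
$\mathcal F(A)=-iF(A)$ and $\iota c=\frac i{2m}c$. Then $A$ solves the
limit equation if and only if $\phi_A(T):=\cU_\infty(-T)\vec A(T)$ has
derivative $\cU_\infty(-T)\mathcal F(A)$.

\begin{lemma}\label{lem:frame}
Let $\phi\in\cH_\infty$, let $c$ be a test function, and
$A\in S_\infty(I)$. Then
\begin{gather}
 \|U(t)\cT_n\phi-\Sigma_nU_\infty\phi\|_{S(\R)}\to0,\label{eq:f1}\\
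 \int_\R\cU(-t)(0,\lambda_n^{-2}\Sigma_nc)dt=\cT_n\psi_c+o(1),\qquad
 \psi_c=\int_\R\cU_\infty(-T)\iota c\,dT,\label{eq:f2}\\
 \int_{t_n+\tau_nI'}\cU(-t)\big(0,-(\Sigma_nA)^5\big)dt
 =\cT_n\int_{I'}\cU_\infty(-T)\mathcal F(A)dT+o(1),\label{eq:f3}
\end{gather}
in $\cH$, uniformly in the interval $I'\subset I$. Moreover,
$\|U(t)\cT_n\phi\|_{L^6}\to0$ uniformly in $t$ for type S, and as
$|t-t_n|\to\infty$ for type I.
\end{lemma}
\begin{proof}
Assume $t_n=x_n=0$. By density, we take $A$ to be a test function, and
$\phi$ in a convenient dense class. For type I, only the decay needs a
proof. It follows from the dispersive estimate, for finitely many modes
with $\hat\phi_j\in C_c^\infty$.

\emph{Type E.} Let $\phi\in C_c^\infty(\mathcal O)^2$. Then
$U_\infty\phi$ is smooth up to the boundary, vanishes there, and has
compact support for $|T|\le R$. On that time interval,
$\Sigma_nU_\infty\phi$ satisfies the Dirichlet condition and solves the
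linear equation up to $o(1)$ in $L^1L^2$. This gives \eqref{eq:f1}
restricted to $|T|\le R$, and
$\cU(\tau_nT)G_n\phi-G_n\cU_\infty(T)\phi\to0$. Integrating the latter
in $T$ gives \eqref{eq:f2} and \eqref{eq:f3}.

For $|T|>R$, let $\Pi$ be the projection onto $m_j\ge\eps/\lambda_n$,
$\omega\le1/(\eps\lambda_n)$. Then
$\|(1-\Pi)G_n\phi\|_\cH\lesssim\eps$. This follows from
$\|\omega G_n\phi\|_\cH\lesssim\lambda_n^{-1}$, and from the dual of
\eqref{eq:bern} with $q=\infty$, since the support in $y$ has area
$O(\lambda_n^2)$. The two components of $G_n\phi$ are
$O(\lambda_n^{3/2})$ and $O(\lambda_n^{1/2})$ in $L^1_xL^2_y$. The
dispersive estimate in $x$ and \eqref{eq:bern} then give
\[
 \|U(t)\Pi G_n\phi\|_{L^\infty}\le C_\eps\lambda_n^{-1/2}|T|^{-1/2},
 \qquad\|U(t)\Pi G_n\phi\|_{L^2}\le C_\eps\lambda_n.
\]
So the $S$ norm of $U(t)G_n\phi$ on $|T|>R$ is at most
$C\eps+C_\eps R^{-1/5}$, and \eqref{eq:f1} follows.

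\emph{Type S.} For $\alpha\in\R$, write
$\xi=\alpha\gamma_nv_n+\gamma_n\zeta/\lambda_n$ and
\[
 \Phi_n(\zeta)=\tau_n\big(\omega_j(\xi)-\alpha\gamma_n
 -v_n\gamma_n\zeta/\lambda_n\big).
\]
If $\alpha=m_j$, Taylor's formula gives $\Phi_n\to\zeta^2/(2m_j)$
locally uniformly. If $\alpha\ne m_j$, then
$\omega_j(\alpha\gamma v)\ne\alpha\gamma$, and $|\Phi_n|\to\infty$. With
$\alpha=m_j$, the $j$-th mode of $\cU(t)G_n\phi$ is exactly
\begin{equation}\label{eq:exact}
 \gamma_n\lambda_n^{-1/2}e^{-im_j\theta}
 \big(e^{-iT\Phi_n(D)}\phi_j\big)(X).
\end{equation}
Take finitely many modes, with $\hat\phi_j\in C_c^\infty$. Since
$\gamma_n/\omega_j(\xi)\to1/m_j$, \eqref{eq:f1} holds on $|T|\le R$.
Moreover, $U(t)G_n\phi$ is bounded in $L^2$, and it is
$O(\lambda_n^{-1/2}\<T\>^{-1/2})$ in $L^\infty$ by van der Corput's
lemma. This handles $|T|>R$ and the $L^6$ norm.

The sources in \eqref{eq:f2} and \eqref{eq:f3} are finite sums of terms
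$\lambda_n^{-5/2}e^{-i\alpha\theta}h_\alpha(T,X,y)$. Up to a uniformly
small error in $L^1L^2$, we keep finitely many modes $h_{\alpha,j}e_j$
of $h_\alpha$. Apply $e^{it\omega}$ to such a term, and integrate in
$t$. The Fourier transform of the result at $\xi$ is
\[
 \lambda_n^{1/2}\int_{I'}e^{iT\Phi_n(\zeta)}
 \hat h_{\alpha,j}(T,\zeta)\,dT.
\]
By dominated convergence, the terms with $\alpha\neq m_j$ tend to zero
in $L^2_\xi$, uniformly in $I'$. The others give the announced limits:
the $j$-th mode of $G_n\phi$ has Fourier transform
$\lambda_n^{1/2}\hat\phi_j(\zeta)$, and $h_{m_j,j}$ equals
$c_j/(2m_j)$ for $\lambda_n^{-2}\Sigma_nc$, and $F_j(A)$ for
$(\Sigma_nA)^5$.
\end{proof}

\begin{corollary}\label{cor:approx}
Let $A\in S_\infty(I)$ solve the limit equation. Assume that
$-t_n/\tau_n\in I$ tends to $T_0\in[-\infty,\infty]$. With $\cD$ issued
from $t=0$,
\[
 \Sigma_nA=U(t)\cT_n\phi_A(T_0)+\cD(\Sigma_nA)^5+o(1)
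 \quad\text{in }S(t_n+\tau_nI).
\]
\end{corollary}
\begin{proof}
Since $\phi_A'$ is integrable, \eqref{eq:f1}, Minkowski inequality and
dominated convergence give $\Sigma_nA=U(t)\cT_n\phi_A(T)+o(1)$. By
\eqref{eq:f3}, the remaining error is $U(t)h_n(t)$, where $h_n$ is
absolutely continuous with bounded total variation, and
$\eps_n=\sup_t\|h_n\|_\cH\to0$. Cut time into $O(1/\eps_n)$ intervals on
which this variation is at most $\eps_n$. Then \eqref{eq:stri} gives
$\|U(t)h_n(t)\|_S\lesssim\eps_n^{4/5}$.
\end{proof}

\subsection{Orthogonality}

The \emph{window} $W_n(R)$ of a frame is defined by
$|t-t_n|\le R\tau_n$ and $|x-x_n-v_n(t-t_n)|\le R\lambda_n$, where
$v_n=0$ for types I and E. For type E, we add
$\dist(y,y_n)\le R\lambda_n$. Its measure is comparable to
$\min(\lambda_n^4,\lambda_n^3)$. Two frames are \emph{orthogonal} if
$|W_n(R)\cap W_n'(R)|=o(|W_n(R)|+|W_n'(R)|)$ for every $R$.

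\begin{lemma}\label{lem:orth}
If two frames are orthogonal, then $\cT_n\phi$ is null in the second
one, and $\|\Sigma_nA\,\Sigma_n'A'\|_{L^{5/2}L^5}\to0$, for all
$\phi,A,A'$. If they are not, then along a subsequence, every sequence
null in the first one is null in the second one.
\end{lemma}
\begin{proof}
The vectors $\psi_c$ are dense in $\cH_\infty$. Indeed, a vector
orthogonal to all of them generates a linear solution which is
stationary (types I, E) or zero (type S), so it vanishes. By
\eqref{eq:f2},
\begin{equation}\label{eq:test}
 (f_n,\cT_n\psi_c)_\cH
 =\iint\lambda_n^{-2}\Sigma_nc\ \d_t\big(U(t)f_n\big)+o(1).
\end{equation}
For test functions and $R$ large, with $W_n=W_n(R)$, we have
\[
 |\Sigma_nA|\lesssim\lambda_n^{-1/2}\mathbf 1_{W_n},\quad
 \|\mathbf 1_{W_n}\|_{L^{5/2}L^5}\lesssim\lambda_n,\quad
 |\d_t(\lambda_n^{-2}\Sigma_nc)|\lesssim
 \lambda_n^{1/2}|W_n|^{-1}\mathbf 1_{W_n},
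\]
and the last function is bounded in the dual of $S$. Integrate by parts
in \eqref{eq:test}, and use \eqref{eq:f1} and density. The first
assertion reduces to
\[
 (\lambda_n'/\lambda_n)^{1/2}\frac{|W_n\cap W_n'|}{|W_n'|}
 +(\lambda_n\lambda_n')^{-1/2}
 \|\mathbf 1_{W_n\cap W_n'}\|_{L^{5/2}L^5}\to0.
\]
If $\lambda_n/\lambda_n'$ tends to $0$ or $\infty$, this follows from
the sizes of the windows. Otherwise it follows from orthogonality and
H\"older inequality in time.

If the frames are not orthogonal, then along a subsequence
$\lambda_n\approx\lambda_n'$, so they have the same type, and their
windows meet. For type S, we also have
$|v_n-v_n'|\lesssim1/\lambda_n$, since otherwise the windows overlap
during a time $o(\tau_n)$. Hence the changes of variables
$(T,X)\mapsto(T',X')$ converge. For type S, $\theta'-\theta$ is affine
in $(T,X)$ with bounded slopes, because
$\gamma_n\gamma_n'(1-v_nv_n')-1=O(\lambda_n^{-2})$. Its constant term
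acts through the compact group $\G$. So, along a subsequence, for each
test function $c'$ there is a test function $c$ with
$\lambda_n'^{-2}\Sigma_n'c'=\lambda_n^{-2}\Sigma_nc+o(1)$ in $L^1L^2$.
We conclude by \eqref{eq:test}.
\end{proof}

\subsection{Inverse Strichartz inequality}

We use two known facts. First, if the $h_i$ have Fourier supports in
intervals or parallelograms whose doubles have bounded overlap, then
\cite[Lemma~6.1]{TVV}
\begin{equation}\label{eq:tvv}
 \Big\|\sum h_i\Big\|_{L^p}\lesssim
 \Big(\sum\|h_i\|_{L^p}^{p'}\Big)^{1/p'},\qquad p\ge2.
\end{equation}
Second, summing over dyadic intervals \cite[Theorem~1.3]{BeVa},
\begin{equation}\label{eq:bv}
 \sum_I\big(|I|^{-1/6}\|h\|_{L^{3/2}(I)}\big)^{5/2}
 \lesssim\|h\|_{L^2(\R)}^{5/2}.
\end{equation}

\begin{proposition}\label{prop:inverse}
If $\|f_n\|_\cH\le A$ and $\|U(t)f_n\|_{S(\R)}\ge\eps$, then along a
subsequence there is a frame such that $\cT_n^*f_n\rightharpoonup\phi$,
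with $\|\phi\|_{\cH_\infty}\ge c(A,\eps)>0$.
\end{proposition}
\begin{proof}
Constants depend on $A$ and $\eps$, and we omit the index $n$. By
Lemma~\ref{lem:stri}, there are $K\approx N$ with
$\|w_{N,K}\|_S\gtrsim1$. We rename this function $w$. Interpolation with
the $L^4L^\infty$ bound gives $\|w\|_{L^6}^6\gtrsim N^{-1}$. Also,
$\|w(t)\|_{L^2}\lesssim N^{-1}$.
\smallbreak

\noindent\emph{Step 1: there is $N_0$ such that $N\ge N_0$ implies
$\|w\|_{L^\infty}\gtrsim N^{1/2}$.} On the spectrum of $w$, the velocity
$\xi/\omega$ stays in a fixed compact subset of $(-1,1)$. Cut it into
intervals of small length $\eta$, and write $w=\sum w^i$ accordingly.
Since $|w|^2\lesssim\sum|w^i|^2+\sum_{|i-i'|\ge2}|w^iw^{i'}|$,
\[
 \|w\|_{L^6}^6\lesssim\Big(\sum_i\|w^i\|_{L^6}^2\Big)^3
 +C_\eta\|w\|_{L^\infty}^2\max_{|i-i'|\ge2}\|w^iw^{i'}\|_{L^2}^2.
\]
If $|i-i'|\ge2$, the map
$(\xi,\xi')\mapsto(\xi+\xi',\omega_j(\xi)+\omega_k(\xi'))$ is injective
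on the relevant spectra, with Jacobian at least $\eta$. Plancherel's
theorem for each pair of modes, and \eqref{eq:bern}, give
$\|w^iw^{i'}\|_{L^2}^2\lesssim\eta^{-1}N^{-2}$.

Now assume $\eta K\ge1$, and split $w^i$ into $O(1/\eta)$ pieces
$w^{i,l}$, with $m_j$ in intervals of length $\eta K$. By
\eqref{eq:window} and the proof of Lemma~\ref{lem:stri},
$\|w^{i,l}\|_{L^6}\lesssim\eta^{4/9}N^{5/6}\|w^{i,l}(0)\|_{L^2}$. The
time frequency is $m_j(1-(\xi/\omega)^2)^{-1/2}$. So, for fixed $i$, the
time spectra of the pieces lie in intervals of length $O(\eta K)$ whose
doubles have bounded overlap. By \eqref{eq:tvv}, summing them in
$\ell^2$ costs a factor $\eta^{-1/3}$. Therefore
$\sum_i\|w^i\|_{L^6}^2\lesssim\eta^{2/9}N^{-1/3}$, and it suffices to
fix $\eta$ small.
\smallbreak

\noindent\emph{Step 2: the case $N\ge N_0$.} Pick $(t_n,x_n,y_n)$ where
$|w|\gtrsim N^{1/2}$. If $N$ is bounded, we may assume $N,K$ constant and
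$y_n$ convergent. In the frame of type I centered at $(t_n,x_n)$, the
linear forms $f\mapsto N^{-1/2}w(t_n,x_n,y_n)$ have norm $O(1)$ and
converge strongly, which gives the result.

Let $N\to\infty$. Since $m_j^2=\omega^2-\xi^2$, $w$ is obtained from
$\d_tU(t)f$ by convolution in $(t,x)$ with $Nk(Nt,Nx)$. Here $k$ is a
Schwartz function depending only on $K/N$, which takes finitely many
values. The embedding $H^{3/2}(M)\subset C^{1/2}(M)$ gives
$\|w(t,x,\cdot)\|_{C^{1/2}}\lesssim N$. Hence
$\dist(y_n,\d M)\gtrsim1/N$, and a smooth average of $w(t_n,x_n,\cdot)$
over a disc of radius $c/N$ is still of size $N^{1/2}$. Take the frame
of type E with $\lambda_n=1/N$. It is centered at $y_n$, or at the
nearest boundary point if $N\dist(y_n,\d M)$ is bounded. Truncating $k$
and taking a real or imaginary part, we find a test function $c$ with
$\|c\|_{L^1L^2}\lesssim1$, for which \eqref{eq:test} is bounded from
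below in absolute value. Since $\|\psi_c\|\lesssim1$, we are done.
\smallbreak

\noindent\emph{Step 3: the case $N<N_0$.} One of finitely many modes of
$w$, say $h=e^{-it\omega_j}h_0$, satisfies
$\|h\|_{L^6(\R^2)}\gtrsim1$, and $\omega_j''\approx1$ on the support of
$\hat h_0$. We repeat the standard bilinear argument \cite{BeVa,KSV}.
Let $h_I$ be the part of $h$ with frequencies in a dyadic interval $I$,
and $b=\sup_I|I|^{-1/2}\|h_I\|_{L^\infty}$. Take a Whitney decomposition
$h^2=\sum h_Ih_{I'}$, with $|I|=|I'|$ and $\dist(I,I')$ comparable to a
large fixed multiple of $|I|$. On $I\times I'$,
\[
 \omega_j(\xi)+\omega_j(\xi')-2\omega_j\Big(\frac{\xi+\xi'}2\Big)
 \approx|I|^2,
\]
so \eqref{eq:tvv} applies, with $p=3$. The Jacobian of Step 1 is now
comparable to $|I|$. Hausdorff--Young inequality, and interpolation
between $L^2$ and $L^\infty$, give respectively
\[
 \|h_Ih_{I'}\|_{L^3}\lesssim|I|^{-1/3}\|\hat h_0\|_{L^{3/2}(I)}
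 \|\hat h_0\|_{L^{3/2}(I')},\qquad\|h_Ih_{I'}\|_{L^3}\lesssim b^{2/3}.
\]
Use these bounds with powers $5/4$ and $1/4$, and then \eqref{eq:bv}. We
get $\|h\|_{L^6}^3\lesssim b^{1/6}$. So there are $I_n,t_n,x_n$ with
$|I_n|^{-1/2}|h_{I_n}(t_n,x_n)|\gtrsim1$. If $|I_n|\not\to0$, take the
frame of type I. Otherwise take the frame of type S with
$\lambda_n=1/|I_n|$, such that $m_j\gamma_nv_n$ is the center of $I_n$.
In both cases, the linear forms $f\mapsto|I_n|^{-1/2}h_{I_n}(t_n,x_n)$
have norm $O(1)$ and converge strongly in the frame.
\end{proof}

\begin{corollary}\label{cor:profile}
Let $f_n$ be bounded in $\cH$. Along a subsequence, there are at most
countably many pairwise orthogonal frames, and nonzero profiles
$\phi^i$, such that
\[
 f_n=\sum_{i\le l}\cT^i_n\phi^i+r_n^l,\qquad\sum_i\|\phi^i\|^2<\infty,
 \qquad\lim_l\limsup_n\|U(t)r_n^l\|_{S(\R)}=0,
\]
and $f_n-\cT_n^i\phi^i$ is null in the $i$-th frame.
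\end{corollary}
\begin{proof}
Set $r_n^0=f_n$, and suppose that $r_n^{l-1}$ is null in the first
$l-1$ frames. Stop if $\eps_l=\limsup\|U(t)r_n^{l-1}\|_S$ is zero.
Otherwise, Proposition~\ref{prop:inverse} gives a frame and a weak limit
$\phi^l\ne0$. By Lemma~\ref{lem:orth}, this frame is orthogonal to the
previous ones, and $r_n^l=r_n^{l-1}-\cT_n^l\phi^l$ is null in all $l$
frames. As $\|r_n^{l-1}\|^2=\|\phi^l\|^2+\|r_n^l\|^2+o(1)$, the series
$\sum\|\phi^l\|^2$ converges, which forces $\eps_l\to0$. A diagonal
extraction ends the proof.
\end{proof}

\section{Asymptotic completeness}

We now prove Theorem~\ref{theo:bound}, by the compactness and rigidity
method of Kenig and Merle \cite{KeMe}. Let $\Lambda(E)$ be the supremum
of $\|u\|_{S(I)}$ over all solutions of energy at most $E$ on compact
intervals. By Section~\ref{sec:cauchy}, it suffices to prove that
\[
 E_c=\sup\{E:\ \Lambda(E)<\infty\}>0
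\]
is infinite. We assume that it is finite.

\subsection{From the wave equation to the system}

Bounds can be passed to the Schr\"odinger limit, as observed in
\cite{Nak} for the Klein--Gordon equation on $\R^d$.

\begin{lemma}\label{lem:transfer}
Let $a$ solve \eqref{eq:sys} on a compact interval $I\ni0$. Consider a
frame of type S with $t_n=x_n=v_n=0$, and let $u_n$ solve \eqref{eq:nlw}
with datum $G_na(0)$. Then $E(\vec u_n)\to\frac12\|a(0)\|_\hh^2$, $u_n$
is defined on $\tau_nI$ for large $n$, and for each interval
$I'\subset I$,
\[
 \|a\|_{\cS(I')}\lesssim\|a(0)\|_\hh+\liminf_n\|u_n\|_{S(\tau_nI')}^5.
\]
In particular, if $\frac12\|a(0)\|_\hh^2<E_c$, then $a$ is global and
belongs to $\cS(\R)$.
\end{lemma}
\begin{proof}
The energy converges by the last assertion of Lemma~\ref{lem:frame}.
Corollary~\ref{cor:approx} and Lemma~\ref{lem:stab} give
$\|u_n-\Sigma_na\|_{S(\tau_nI)}\to0$. Apply \eqref{eq:f3} to the
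intervals of an arbitrary partition of $I'$. This bounds the total
variation of $\phi_a$, which is $\|F(a)\|_{L^1(I';\hh)}$, by
$\liminf\|u_n\|^5_{S(\tau_nI')}$. Conclude with \eqref{eq:striS}.
\end{proof}

\subsection{Compactness}

We say that a solution is \emph{bad} in the future, or in the past, if
its Strichartz norm is infinite near that end of its maximal interval.

\begin{proposition}\label{prop:PS}
Let $u_n$ solve \eqref{eq:nlw} on $[t_n^-,t_n^+]\ni0$, with
$\limsup E(\vec u_n)\le E_c$. Assume that its $S$ norms on $[t_n^-,0]$
and on $[0,t_n^+]$ both tend to infinity. Then along a subsequence,
$\vec u_n(0)=G_n\psi+o(1)$ for a frame of type I or S. The solution of
the limit equation with datum $\psi$ is bad in the future.
\end{proposition}
\begin{proof}
Apply Corollary~\ref{cor:profile} to $f_n=\vec u_n(0)$. We may assume
$-t_n^i/\tau_n^i\to T^i\in[-\infty,\infty]$. Let $A^i$ be the maximal
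solution of the $i$-th limit equation with $\phi_{A^i}(T^i)=\phi^i$.

Suppose that no $A^i$ is bad in the future. On $[0,\infty)$, set
\[
 \tilde u_n^l=\sum_{i\le l}\Sigma_n^iA^i+U(t)r_n^l.
\]
By the small data theory,
$\limsup_n\|\Sigma^i_nA^i\|_S\lesssim\|\phi^i\|$ for all but finitely
many $i$. By Lemma~\ref{lem:orth}, the cross terms in
$(\sum_{i\le l}\Sigma_n^iA^i)^5$ tend to zero in $L^1L^2$. Hence
$\limsup_n\|\tilde u_n^l\|_S$ is bounded uniformly in $l$, and
\[
 \lim_l\limsup_n\Big\|(\tilde u_n^l)^5
 -\sum_{i\le l}(\Sigma_n^iA^i)^5\Big\|_{L^1L^2}=0.
\]
By Corollary~\ref{cor:approx} and Lemma~\ref{lem:stab}, $u_n$ is then
bounded in $S([0,\infty))$, a contradiction.

So some $A^i$ is bad in the future. It cannot be of type E. We have
\[
 E(f_n)=E(\cT_n^i\phi^i)+E(f_n-\cT_n^i\phi^i)+o(1).
\]
For the quadratic part, this is weak convergence. For the potential
part, use the Brezis--Lieb lemma if the type is I and $T^i$ is finite,
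and the $L^6$ decay of Lemma~\ref{lem:frame} otherwise. The limit of
$E(\cT_n^i\phi^i)$ is $E(\vec A^i)$ for type I, and
$\frac\gamma2\|\phi^i\|_\hh^2$ for type S. It is at least $E_c$, by the
definition of $E_c$ and by Lemma~\ref{lem:transfer} respectively. Hence
$f_n-\cT_n^i\phi^i\to0$ in $\cH$, and there is no other profile.

The same reasoning for negative times shows that $A^i$ is also bad in
the past. Thus $T^i$ is finite. For type I, take $\psi=\vec A^i(T^i)$.
For type S, \eqref{eq:exact} gives the result after changing $x_n$, with
$\psi=gA^i(T^i)$ for some $g\in\G$.
\end{proof}

\begin{lemma}\label{lem:noS}
Type S does not occur in Proposition~\ref{prop:PS}.
\end{lemma}
\begin{proof}
Otherwise, there is a solution $a$ of \eqref{eq:sys} on $[0,T_+)$, bad
in the future, with $\frac12\|a\|_\hh^2\le E_c$. Let $T_k\to T_+$. Choose
$T_k'<T_+$ with $\|a\|_{\cS([T_k,T_k'])}\ge k$. Apply
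Lemma~\ref{lem:transfer} to $a(T_k+\cdot)$, on $[-T_k,T_k'-T_k]$. If
$\lambda_k$ grows fast enough, the data $G_ka(T_k)$ satisfy the
assumptions of Proposition~\ref{prop:PS}. We may also require that their
$L^2$ norms on unit intervals in $x$ tend to zero uniformly, which rules
out type I. So, along a subsequence, $G_ka(T_k)=G_k'\psi+o(1)$ for
another frame of type S. Now $G_k$ is unitary from $\hh$ onto $\cH$, and
$G_k^{-1}G_k'$ is $(\gamma_k')^{1/2}$ times a symmetry of \eqref{eq:sys}.

Thus $\{a(T):0\le T<T_+\}$ is precompact modulo symmetries. As these are
isometries, lifting successive finite $2^{-i}$-nets shows that this set
is contained in the orbit of a compact subset of $\hh\setminus\{0\}$.
The solutions issued from this compact set exist on a common interval,
which we rescale to $[0,1]$. They form a compact set $\cK$. Proceeding
step by step from $T=0$, we obtain a chain. This contradicts
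Proposition~\ref{prop:chain}.
\end{proof}

\subsection{End of the argument}

By the definition of $E_c$, there is a sequence as in
Proposition~\ref{prop:PS}. With Lemma~\ref{lem:noS}, it yields a
solution $u$ of \eqref{eq:nlw} on $[0,T_+)$, bad in the future, of
energy at most $E_c$. Apply the same two results to $u(t_k+\cdot)$, for
any $t_k\to T_+$. It follows that the forward orbit of $u$ is precompact
modulo translations in $x$. The local existence time is then uniform,
so $T_+=\infty$. As for \eqref{eq:steps}, the centers at consecutive
steps stay at bounded distance from each other. So there is a Lipschitz
function $x(t)$ such that $\{\vec u(t,\cdot+x(t)):t\ge0\}$ is precompact
in $\cH$. Since the energy is positive, compactness also gives
\begin{equation}\label{eq:low}
 \inf_{t\ge0}\int_t^{t+1}\|u(s)\|_{L^6}^6ds>0.
\end{equation}

Introduce the marginals
\begin{gather*}
 e=\int_M\Big(\frac{u_t^2+u_x^2+|\nabla_yu|^2+\mu u^2}2+\frac{u^6}6\Big),\\
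 p=-\int_Mu_tu_x,\qquad q=\int_M(u_t^2+u_x^2)-e.
\end{gather*}
They satisfy $\d_te+\d_xp=0$ and $\d_tp+\d_xq=0$. This is checked by
projecting onto finitely many modes and regularizing in $x$, since
$u^5\in L^1_{\rm loc}L^2$. The constant $v=\int p\,dx/\int e\,dx$
satisfies $|v|<1$. Using \eqref{eq:nlw}, we compute
\[
 \int_\R(q-2vp+v^2e)dx=\|u_x+vu_t\|_{L^2}^2
 +(1-v^2)\Big(\frac13\|u\|_{L^6}^6
 +\frac12\frac d{dt}\int_{\R\times M}uu_t\Big).
\]
Set $\mathcal V_R(t)=\int R\arctan\big(\frac{x-x(t)}R\big)(p-ve)dx$.
Then $|\mathcal V_R|\lesssim R$, and
\[
 \dot{\mathcal V}_R=\int\frac{q-2vp+v^2e+(v-\dot x)(p-ve)}
 {1+(x-x(t))^2/R^2}dx.
\]
By compactness, replacing the denominator by $1$ produces an error which
tends to zero as $R\to\infty$, uniformly in $t$. Recall that
$\int(p-ve)dx=0$, and that $\int uu_t$ is bounded since $m_1>0$.
Averaging over $[0,T]$, and letting $T\to\infty$ and then $R\to\infty$,
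we find
\[
 \lim_{T\to\infty}\frac1T\int_0^T\|u(t)\|_{L^6}^6dt=0.
\]
This contradicts \eqref{eq:low}. Hence $E_c=\infty$, and
Theorems~\ref{theo:bound} and~\ref{theo:scatt} are proved.

\begin{remark}
Since $E_c=\infty$, Lemma~\ref{lem:transfer} shows that every solution
of \eqref{eq:sys} with datum in $\hh$ is global, belongs to $\cS(\R)$,
and therefore scatters.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ACS} P.~Antonelli, R.~Carles, and J.~Drumond Silva,
\emph{Scattering for nonlinear Schr\"odinger equation under partial
harmonic confinement}, Comm. Math. Phys., 334 (2015).

\bibitem{BaGe} H.~Bahouri and P.~G\'erard, \emph{High frequency
approximation of solutions to critical nonlinear wave equations}, Amer.
J. Math., 121 (1999).

\bibitem{BaSh} H.~Bahouri and J.~Shatah, \emph{Decay estimates for the
critical semilinear wave equation}, Ann. Inst. H. Poincar\'e Anal. Non
Lin\'eaire, 15 (1998).

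\bibitem{BeVa} P.~B\'egout and A.~Vargas, \emph{Mass concentration
phenomena for the $L^2$-critical nonlinear Schr\"odinger equation},
Trans. Amer. Math. Soc., 359 (2007).

\bibitem{BSS} M.~D. Blair, H.~F. Smith, and C.~D. Sogge,
\emph{Strichartz estimates for the wave equation on manifolds with
boundary}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, 26 (2009).

\bibitem{BLP} N.~Burq, G.~Lebeau, and F.~Planchon, \emph{Global existence
for energy critical waves in 3-D domains}, J. Amer. Math. Soc., 21 (2008).

\bibitem{CaGa} R.~Carles and C.~Gallo, \emph{Scattering for the nonlinear
Schr\"odinger equation with a general one-dimensional confinement}, J.
Math. Phys., 56 (2015).

\bibitem{CGZ} X.~Cheng, Z.~Guo, and Z.~Zhao, \emph{On scattering for the
defocusing quintic nonlinear Schr\"odinger equation on the
two-dimensional cylinder}, SIAM J. Math. Anal., 52 (2020).

\bibitem{Do3} B.~Dodson, \emph{Global well-posedness and scattering for
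the mass critical nonlinear Schr\"odinger equation with mass below the
mass of the ground state}, Adv. Math., 285 (2015).

\bibitem{Do1} B.~Dodson, \emph{Global well-posedness and scattering for
the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when
$d=1$}, Amer. J. Math., 138 (2016).

\bibitem{Do2} B.~Dodson, \emph{Global well-posedness and scattering for
the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when
$d=2$}, Duke Math. J., 165 (2016).

\bibitem{FoHa} L.~Forcella and L.~Hari, \emph{Large data scattering for
the defocusing NLKG on waveguide $\R^d\times\mathbb T$},
arXiv:1709.03101.

\bibitem{HaPa} Z.~Hani and B.~Pausader, \emph{On scattering for the
quintic defocusing nonlinear Schr\"odinger equation on
$\R\times\mathbb T^2$}, Comm. Pure Appl. Math., 67 (2014).

\bibitem{HaVi} L.~Hari and N.~Visciglia, \emph{Small data scattering for
energy-subcritical and critical nonlinear Klein Gordon equations on
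product spaces}, arXiv:1603.06762.

\bibitem{IIO} M.~Ikeda, T.~Inui, and M.~Okamoto, \emph{Scattering for the
one-dimensional Klein--Gordon equation with exponential nonlinearity},
arXiv:1902.09973.

\bibitem{KeMe} C.~E. Kenig and F.~Merle, \emph{Global well-posedness,
scattering and blow-up for the energy-critical focusing non-linear wave
equation}, Acta Math., 201 (2008).

\bibitem{KSV} R.~Killip, B.~Stovall, and M.~Visan, \emph{Scattering for
the cubic Klein--Gordon equation in two space dimensions}, Trans. Amer.
Math. Soc., 364 (2012).

\bibitem{LaLa} D.~Lafontaine and C.~Laurent, \emph{On scattering and
profile decomposition for critical nonlinear waves outside weakly
trapping obstacles}, arXiv:2604.15947.

\bibitem{LeRa} P.~H. Lesky and R.~Racke, \emph{Nonlinear wave equations
in infinite waveguides}, Comm. Partial Differential Equations, 28 (2003).

\bibitem{MSS} J.~Metcalfe, C.~D. Sogge, and A.~Stewart, \emph{Nonlinear
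hyperbolic equations in infinite homogeneous waveguides}, Comm. Partial
Differential Equations, 30 (2005).

\bibitem{Nak} K.~Nakanishi, \emph{Transfer of global wellposedness from
nonlinear Klein--Gordon equation to nonlinear Schr\"odinger equation},
Hokkaido Math. J., 37 (2008).

\bibitem{PlVe} F.~Planchon and L.~Vega, \emph{Bilinear virial identities
and applications}, Ann. Sci. \'Ec. Norm. Sup\'er., 42 (2009).

\bibitem{ShSt} J.~Shatah and M.~Struwe, \emph{Well-posedness in the
energy space for semilinear wave equations with critical growth},
Internat. Math. Res. Notices (1994).

\bibitem{SmSo} H.~F. Smith and C.~D. Sogge, \emph{On the $L^p$ norm of
spectral clusters for compact manifolds with boundary}, Acta Math., 198
(2007).

\bibitem{So} C.~D. Sogge, \emph{Concerning the $L^p$ norm of spectral
clusters for second-order elliptic operators on compact manifolds}, J.
Funct. Anal., 77 (1988).

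\bibitem{TVV} T.~Tao, A.~Vargas, and L.~Vega, \emph{A bilinear approach
to the restriction and Kakeya conjectures}, J. Amer. Math. Soc., 11
(1998).

\bibitem{TzVi12} N.~Tzvetkov and N.~Visciglia, \emph{Small data
scattering for the nonlinear Schr\"odinger equation on product spaces},
Comm. Partial Differential Equations, 37 (2012).

\bibitem{TzVi16} N.~Tzvetkov and N.~Visciglia, \emph{Well-posedness and
scattering for nonlinear Schr\"odinger equations on
$\R^d\times\mathbb T$ in the energy space}, Rev. Mat. Iberoam., 32 (2016).

\bibitem{Wang} J.~Wang, \emph{A new proof of global well-posedness for
the mass-critical nonlinear Schr\"odinger equation and its extension to
Hamiltonian systems}, arXiv:2611.41180.

\bibitem{YaZh} K.~Yang and L.~Zhao, \emph{Global well-posedness and
scattering for mass-critical, defocusing, infinite dimensional
vector-valued resonant nonlinear Schr\"odinger system}, SIAM J. Math.
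Anal., 50 (2018).

\end{thebibliography}
\end{document}
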